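\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\db}{\bar\partial}
\newcommand{\heff}{h_{\mathrm{eff}}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{notations}{Notations}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Soliton resolution into skyrmions for (LLG)]{Soliton resolution into Bloch skyrmions for the Landau-Lifshitz-Gilbert equation in a strong field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove soliton resolution, for large data of any topological degree, for the two-dimensional Landau-Lifshitz-Gilbert equation with exchange, Dzyaloshinskii-Moriya and Zeeman interactions. Fix a degree $\pm N$ and an energy level below $4\pi(N+2)$. If the applied field is strong enough, then for any positive damping and without symmetry, every solution decomposes as $t\to+\infty$ into a fixed number of Bloch skyrmions moving apart, plus collapsing harmonic bubbles. Below a second, lower threshold nothing collapses, and data of degree $-N$ split into exactly $N$ skyrmions. The main step is a Liouville theorem: in this energy range the only critical points, stable or not, are the ferromagnetic state and the Bloch skyrmion.
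\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Micromagnetic energy and skyrmions}

A thin chiral ferromagnet in a perpendicular field carries localized textures, called skyrmions, which behave like particles. This article is about whether a general magnetization eventually turns into a collection of such particles.

Magnetizations belong to $H^s_*=\{m:\R^2\to\Sp : m-e_3\in H^s(\R^2)\}$, $s\ge1$. For a field of strength $h>1$, their energy is
\[
E(m)=E_{ex}+E_{DMI}+hE_Z=\int_{\R^2}\Big(\frac{|\nabla m|^2}{2}+(m-e_3)\cdot\nabla\times m+\frac h2|m-e_3|^2\Big),
\]
and their skyrmion number, or degree, is the integer $Q(m)=\frac1{4\pi}\int m\cdot\partial_1m\times\partial_2m$. With $\mathcal B_\pm(m)=(\partial_1m\pm m\times\partial_2m,\ \partial_2m\mp m\times\partial_1m)$, one has
\begin{equation}\label{bogo}
E_{ex}(m)\mp4\pi Q(m)=\tfrac14\|\mathcal B_\pm(m)\|_{L^2}^2 .
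\end{equation}
Since $|E_{DMI}|\le\|m-e_3\|_{L^2}\|\nabla m\|_{L^2}$, it follows that
\begin{equation}\label{coer}
E\ge(1-h^{-1/2})(E_{ex}+hE_Z)\ge(1-h^{-1/2})\,4\pi|Q| .
\end{equation}
So in a strong field a unit of degree costs at least about $4\pi$, and a skyrmion-antiskyrmion pair at least about $8\pi$. The critical points of $E$ are the solutions of $m\times\heff(m)=0$, where $\heff(m)=\Delta m-2\nabla\times m-h(m-e_3)$.

\subsection{The Bloch skyrmion and other static solutions}

We rely on the following facts.

\begin{prop}[\cite{Me,LM}]\label{prop:sk}
Every critical point in $H^1_*$ lies in $H^s_*$ for all $s$ and satisfies $E_{DMI}+2hE_Z=0$. For $h$ large, there is a unique critical point given in polar coordinates by
\[
m_*(r,\varphi)=\big(-\sin\theta(r)\sin\varphi,\ \sin\theta(r)\cos\varphi,\ \cos\theta(r)\big),
\]
with $\theta$ decreasing from $\pi$ to $0$. It satisfies $Q(m_*)=-1$ and $0<E_*:=E(m_*)<4\pi$.
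\end{prop}

This is the \emph{Bloch skyrmion}. Melcher \cite{Me} proved that $E$ attains its infimum in degree $-1$, and Li and Melcher \cite{LM} that $m_*$ is a strict local minimizer modulo translations. The minimizers were recently identified with the translates of $m_*$, by calibration, in \cite{Du,Li}; see \cite{DFMSS} for the easy-axis model. Conformal limits such as $h\to\infty$ are studied in \cite{DM,GW,BMS}. Minimizers of higher degree are considered in \cite{MSS} on bounded domains and in \cite{IMRS} for a quartic potential.

These results concern minimizers or symmetric fields, whereas any critical point, even an unstable one, may appear in the long-time dynamics. Distant skyrmions are known to repel at the level of formal asymptotics (see for instance \cite{RSN}), but this says nothing about skyrmions that overlap. At moderate fields, static solutions of every degree are in fact observed numerically \cite{RK}.

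\subsection{The Landau-Lifshitz-Gilbert flow}

For a damping $\alpha>0$, the magnetization evolves by
\begin{equation}\label{llg}\tag{LLG}
\partial_tm=m\times\heff(m)-\alpha\, m\times\big(m\times\heff(m)\big).
\end{equation}
The equation is energy critical, and already for the exchange energy alone it has solutions that blow up in finite time \cite{WZZ}. For large data we therefore use the class of solutions introduced in \cite{St} and adapted to the Landau-Lifshitz equation in \cite{GH,Ha}.

A \emph{Struwe solution} is a map $m$ with $m-e_3\in C([0,\infty),L^2)$ for which there are times $0=T_0<\dots<T_p<T_{p+1}=\infty$ such that, on each interval $I=(T_i,T_{i+1})$, $m$ solves \eqref{llg} and
\[
m\in C\big([T_i,T_{i+1}),H^1_*\big)\cap C(I,H^2_*)\cap L^2_\loc(I,H^3_*).
\]
At the \emph{singular times} $T_1,\dots,T_p$, we require that $\|m(t)-e_3\|_{H^2}$ be unbounded as $t\uparrow T_i$.

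\begin{thm}\label{thm:struwe}
Let $h>1$ and $\alpha>0$. Every $m_0\in H^1_*$ is the initial value of a Struwe solution. For any Struwe solution, $Q$ is constant between singular times, and there
\begin{equation}\label{diss}
\frac{d}{dt}E(m)=-\alpha\|m\times\heff(m)\|_{L^2}^2=-\frac{\alpha}{1+\alpha^2}\|\partial_tm\|_{L^2}^2 .
\end{equation}
If $Q$ jumps by $q_i$ at a singular time $T_i$, then $E$ drops by at least $4\pi\max(1,|q_i|)$.
\end{thm}

The proof is standard and is recalled in Appendix~\ref{app:struwe}.

\subsection{Main results: soliton resolution and absence of bound states}

Berthoumieu and C\^ote \cite{BC} proved that for large $h$ the skyrmion $m_*$ is asymptotically stable, under $H^2$ perturbations that are small in a sense slightly stronger than $H^1$. Our main result describes the dynamics of data that need not be close to any skyrmion. By a \emph{bubble} we mean a non-constant harmonic map $\omega:\R^2\to\Sp$ of finite energy. It is rational in $z$ or in $\bar z$, and $E_{ex}(\omega)=4\pi|Q(\omega)|$.

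\begin{thm}[Soliton resolution]\label{thm:main}
Let $N\ge0$ be an integer and $0<\delta<8\pi$. There exists $h_*(N,\delta)$ such that the following holds for $h\ge h_*$ and all $\alpha>0$. Let $m$ be a Struwe solution whose initial value $m_0\in H^1_*$ satisfies
\begin{equation}\label{thr}
|Q(m_0)|=N,\qquad E(m_0)\le4\pi(N+2)-\delta .
\end{equation}
Then there are integers $J,K\ge0$ with $J+K\le N$, and points $x_1(t),\dots,x_J(t)$, such that
\begin{equation}\label{res}
m(t)=e_3+\sum_{j=1}^J\big(m_*(\cdot-x_j(t))-e_3\big)+\eta(t),
\end{equation}
where, as $t\to+\infty$,
\[
|x_i(t)-x_j(t)|\to\infty\quad(i\ne j),\qquad\|\eta(t)\|_{L^2}\to0,\qquad\tfrac12\|\nabla\eta(t)\|_{L^2}^2\to4\pi K .
\]
Moreover:
\begin{enumerate}[label=\rm(\roman*)]
\item Every sequence $t_n\to\infty$ has a subsequence for which there are bubbles $\omega_l$ with $\sum_l|Q(\omega_l)|=K$, points $z_l^n$ and scales $\lambda_l^n\to0$ such that
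\[
\nabla\Big[\eta(t_n)-\sum_l\omega_l\Big(\frac{\cdot-z^n_l}{\lambda^n_l}\Big)\Big]\to0\quad\text{in }L^2 .
\]
\item If $Q(m_0)\ge0$, then $J=0$. If $Q(m_0)=-N$, then $J\ge\dfrac{4\pi N-E(m_0)}{4\pi-E_*}$.
\item If $Q(m_0)=-N<0$ and $E(m_0)\le(N-1)E_*+4\pi$, then there is no singular time, $J=N$, and $\eta(t)\to0$ in $H^1$.
\end{enumerate}
\end{thm}

Condition \eqref{thr} asks only that the energy be too low to create an additional pair. Any harmonic map of degree $\pm N$ with value $e_3$ at infinity, once truncated and shrunk, has energy as close to $4\pi N$ as one wishes, which leaves almost $8\pi$ to spare. By (ii), positive degree is entirely lost through collapse, in finite or infinite time.

Related results for dissipative equations include soliton resolution for the damped Klein-Gordon equation on the line \cite{CMY}, the stability of pairs of domain walls in nanowires \cite{CF}, and the continuous-time bubble decomposition for the harmonic map flow \cite{JLS}. In those problems the relevant static solutions are either known from an ODE or left unspecified. Here their identification is the main difficulty.

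\begin{thm}[Liouville theorem]\label{thm:liou}
Let $N\ge1$ be an integer and $0<\delta<8\pi$. There exists $h_1(N,\delta)$ such that for $h\ge h_1$, every critical point $m\in H^1_*$ with
\begin{equation}\label{thr2}
|Q(m)|\le N,\qquad E(m)\le4\pi\big(|Q(m)|+2\big)-\delta,
\end{equation}
is either $e_3$ or a translate of $m_*$.
\end{thm}

In particular, in this range there is no bound state of two or more skyrmions, whatever its Morse index. The constants $h_*$ and $h_1$ come from a compactness argument and are not explicit. We make no claim for energies above $4\pi(N+2)$, nor for $\alpha=0$.

The proof of Theorem~\ref{thm:liou} studies a sequence of critical points with $h\to\infty$. Section~\ref{sec:first} rewrites the equation as a $\db$-system and shows that the sequence concentrates on small \emph{cores}, each modelled on a rational map. Section~\ref{sec:rigid} contains the main new idea: a sum-of-squares identity which forces these rational maps to have degree one. In Section~\ref{sec:rep} we prove that cores repel at all distances, so that there is only one. Section~\ref{sec:pert} excludes smaller bubbles inside this core and identifies the solution with $m_*$. Both theorems are deduced in Section~\ref{sec:proof}.

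\begin{notations}
We identify $\R^2$ with $\C$, set $\partial=\frac12(\partial_1-i\partial_2)$, $\db=\frac12(\partial_1+i\partial_2)$, and write $B_r=B(0,r)$. When working with sequences we omit the index and extract subsequences without notice. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ are independent of the index, and $o(\cdot)$ refers to the limit along the sequence. The tension field is $\tau(m)=\Delta m+|\nabla m|^2m$.
\end{notations}

\section{First-order formulation}\label{sec:first}

\subsection{Complex coordinates}

In Sections~\ref{sec:first} to~\ref{sec:pert} we use $k=h^{-1/2}$ and the variable $z=(x_1+ix_2)/(2k)$. We set
\[
w=\frac{m_2+im_1}{1+m_3},\qquad v=\frac1w,\qquad U=\frac{1+m_3}2=\frac1{1+|w|^2},\qquad V=1-U,
\]
and $\mu=(m_2+im_1)/2=Uw=V\bar v$, so that $|\mu|^2=UV$. For the skyrmion, $w_*=\tan(\theta/2)e^{-i\varphi}$. A direct computation gives
\begin{equation}\label{dens}
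\begin{gathered}
E_{ex}+4\pi Q=8\int U^2|\db w|^2,\qquad E_{ex}-4\pi Q=8\int U^2|\partial w|^2,\\
E_{DMI}=16k\Re\int U^2w^2\,\overline{\partial w},\qquad hE_Z=8\int V .
\end{gathered}
\end{equation}
Since $\db\mu=U^2(\db w-w^2\overline{\partial w})$, the energy density equals, up to null Lagrangians,
\begin{equation}\label{lag}
8\big(U^2|\db w+k|^2+W\big),\qquad W=V+k^2(1-U^2).
\end{equation}
Completions of the square of this kind go back to \cite{Me,BRS}. We write $W'=dW/dV=1+2k^2U$ and define
\[
\psi_0=U^2\big(\overline{\db w}+k\big),\qquad\Psi=(\psi_0,\psi_1,\psi_2)=\psi_0\,(1,w,w^2).
\]
In the other chart, $\Psi=V^2(k\bar v^2-\overline{\db v})\,(v^2,v,1)$. Hence $\Psi$ is an affine function of $\nabla m$ with coefficients smooth in $m\in\Sp$. We use the norm $|\Psi|^2=|\psi_0|^2+2|\psi_1|^2+|\psi_2|^2=U^2|\db w+k|^2$.

\begin{lem}\label{lem:sys}
A critical point satisfies, in the respective charts,
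\begin{equation}\label{eqw}
\db w=U^{-2}\bar\psi_0-k,\qquad\db v=kv^2-V^{-2}\bar\psi_2,
\end{equation}
and on the whole plane
\begin{equation}\label{eqpsi}
\begin{aligned}
\db\psi_0&=\bar\mu\,(UW'-2|\Psi|^2),\\
\db\psi_1&=|\mu|^2W'+m_3|\Psi|^2-k\psi_0,\\
\db\psi_2&=\mu\,(VW'+2|\Psi|^2)-2k\psi_1 .
\end{aligned}
\end{equation}
The function $\psi_0\partial w=-\psi_2\partial v$ is smooth on $\C$, and
\begin{equation}\label{stress}
\db(\psi_0\partial w)=\partial(W+k\bar\psi_0).
\end{equation}
\end{lem}

\begin{proof}
Equation \eqref{eqw} is the definition of $\Psi$. The first line of \eqref{eqpsi} is the Euler-Lagrange equation of \eqref{lag}, and the other two follow from it and $\psi_0\db w=|\Psi|^2-k\psi_0$. Next, by \eqref{eqw},
\[
\psi_0\,\partial\db w=2|\Psi|^2(\bar\mu\,\partial w+\mu\,\partial\bar w)+(\partial\bar w+k)\,\partial\bar\psi_0 .
\]
Adding $\partial w\,\db\psi_0$ and using $\partial V=U(\bar\mu\,\partial w+\mu\,\partial\bar w)$, we obtain \eqref{stress}. These identities extend to the closure of $\{m\ne-e_3\}$ by continuity, and are trivial elsewhere.
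\end{proof}

\subsection{Bubbles and cores}

We call \emph{admissible} a sequence of critical points $m\not\equiv e_3$ that satisfy \eqref{thr2}, with $N$ and $\delta$ fixed and $h\to\infty$. The skyrmions $m_*$ form such a sequence. The next lemma exploits a bound on one half of the Dirichlet energy, an idea which goes back to Topping (see \cite{To}).

\begin{lem}\label{lem:bub}
Along an admissible sequence, $Q(m)<0$ and $\varepsilon:=k+\|\Psi\|_{L^\infty}\to0$. There are finitely many bubbles $\omega_l$, rational in $z$ in the chart $w$, with centers $z_l$ and scales $\lambda_l\to0$ as in Theorem~\ref{thm:QT}, such that $Q(m)=\sum_lQ(\omega_l)$ and
\begin{equation}\label{tree}
m=e_3+\sum_l\Big(\omega_l\Big(\frac{\cdot-z_l}{\lambda_l}\Big)-\omega_l(\infty)\Big)+o(1)\quad\text{uniformly on }\C .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{coer}, $E_{ex}$ is bounded. The identity $E_{DMI}+2hE_Z=0$ and \eqref{dens} give
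\begin{equation}\label{poho}
\int V\le k\int V\,U|\partial w| .
\end{equation}
Hence $\int V\lesssim k^2$. As $|\tau(m)|\lesssim k|\nabla m|+|m-e_3|$, both $m-e_3$ and $\tau(m)$ tend to $0$ in $L^2$.

Suppose first that $Q\le0$. By \eqref{coer}, \eqref{thr2} and \eqref{dens}, eventually $8\int U^2|\db w|^2\le8\pi-\delta/2$. Assume that $M=\|\Psi\|_{L^\infty}$ stays away from $0$, and choose $z'$ with $|\Psi(z')|\ge M/2$. Since $|\db\Psi|\lesssim1+|\Psi|^2$, the maps $M^{-1}\Psi(z'+\cdot/M)$ converge locally uniformly to a non-zero limit. The maps $m(z'+\cdot/M)$ converge weakly in $H^1_\loc$ to a harmonic map of finite energy, and the previous limit is the field $\Psi$ of this map, with $k=0$. So this map is not holomorphic. It is then non-constant and antiholomorphic, and has $8\int U^2|\db w|^2\ge8\pi$. This contradicts lower semicontinuity. Thus $\varepsilon\to0$.

If $Q\ge0$, the same argument applies to $-m$, which satisfies \eqref{eqpsi} with $W'=-1+2k^2U$. It yields $\|U\partial w\|_{L^\infty}\to0$, and \eqref{poho} gives $m\equiv e_3$, which is excluded.

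By Theorem~\ref{thm:QT}(a), $m\to e_3$ uniformly outside a bounded number of unit discs. Testing $\tau(m)$ against a cut-off multiple of $m-e_3$ shows that $\nabla m\to0$ in $L^2$ outside slightly larger discs. Near these discs we apply Theorem~\ref{thm:QT}(b), with weak limit $e_3$. The bubbles are holomorphic because $\varepsilon\to0$.
\end{proof}

We say that bubble $l$ lies inside bubble $j$ if $\lambda_l=o(\lambda_j)$ and $|z_l-z_j|=O(\lambda_j)$. The \emph{cores} are the bubbles that lie inside no other. There is at least one, since $Q\neq0$. By \eqref{orth}, distinct cores satisfy
\[
d_{ij}:=|z_i-z_j|\gg\lambda_i+\lambda_j .
\]
Evaluating \eqref{tree} at $z_j+\lambda_jy$ shows that $\omega_j(\infty)=e_3$ for each core. We fix a small absolute constant $t_0>0$. By \eqref{tree}, there is a fixed $R\ge1$ such that
\begin{equation}\label{small}
|w|\le t_0\quad\text{outside the discs }B(z_j,R\lambda_j),\ j\text{ a core}.
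\end{equation}

\section{Rigidity in the conformal limit}\label{sec:rigid}

At the scale of a core, the system \eqref{eqw}--\eqref{eqpsi} converges to the overdetermined problem \eqref{red} below. Formally, \eqref{red} says that $w$ is a critical point of the renormalized Zeeman energy among rational maps with a given residue at infinity. For $s>0$ let
\[
L(s)=\log\Big(1+\frac1s\Big),\qquad g(s)=L(s)-\frac1{1+s}.
\]
The inequalities $\frac{2x}{2+x}<\log(1+x)<x$, valid for $x>0$, give
\begin{equation}\label{logs}
g>0,\qquad1-sL>0,\qquad(1+2s)L-2>0 .
\end{equation}

\begin{prop}\label{prop:rigid}
Let $w$ be a non-constant rational function with $w(\infty)=0$, and let $\phi:\C\to\C$ be continuous, with
\begin{equation}\label{red}
\db\phi=\frac{\bar w}{(1+|w|^2)^2},\qquad w^2\phi\in L^\infty_\loc,\qquad\int_{B_r}|\phi|=o(r^3)\ \text{ as }r\to\infty .
\end{equation}
Then $w=a/(z-z_0)$ for some $a\ne0$ and $z_0\in\C$, and $\phi=\bar a\,g(|w|^2)$.
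\end{prop}

\begin{proof}
We write $s=|w|^2$, $U=1/(1+s)$, $V=sU$, and evaluate $L$ and $g$ at $s$.

\emph{Step 1: the residue at infinity.} The functions $\phi$ and $w^2\phi$ are locally bounded, and their $\db$-derivatives extend smoothly across the poles of $w$. So both are smooth. Write $w=a/z+O(z^{-2})$ at infinity. There, $\db(\phi-\bar a\log|z|^2)$ is $\bar z^{-2}$ times a smooth function of $1/z$. The growth condition excludes a singular holomorphic part, so
\begin{equation}\label{infty}
\phi-\bar a\log|z|^2\ \text{ is a smooth function of $1/z$ near }z=\infty .
\end{equation}
The form $-w\,\partial\phi\,dz+V^2d\bar z$ is smooth on $\C$. It is closed, because $w\,\partial(U^2\bar w)=-\partial(V^2)$. Call $P$ a primitive. By \eqref{infty}, $P$ is bounded and $w\,\partial\phi=|a|^2z^{-2}+O(|z|^{-3})$. Stokes' formula for $z\,dP$ on large discs gives $\int V^2=\pi|a|^2$. Hence $a\ne0$.

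\emph{Step 2: a sum of squares.} Away from the zeros and poles of $w$, set
\[
f=\frac\phi g,\qquad Y=P-Uwf,\qquad X=z-\frac{\bar f}{w}-\bar Y .
\]
These three functions are constant for the solutions in the statement. From $g'(s)=-U^2/s$ we get $\partial g=-U^2w'/w$, and the equation for $\phi$ becomes
\begin{equation}\label{eqf}
g\,\db f=U^2\bar w\Big(1+\frac{f\,\overline{w'}}{\bar w^2}\Big).
\end{equation}
Using $\partial(Uw)=U^2w'$, $\db(Uw)=-U^2w^2\overline{w'}$ and \eqref{eqf}, we find
\begin{align*}
\partial Y&=-wg\,\partial f+U^2w'f-U^2w'f-Uw\,\partial f=-wL\,\partial f,\\
\db Y&=V^2+U^2w^2\overline{w'}f-Uw\,\db f=w(sg-U)\,\db f=-w(1-sL)\,\db f .
\end{align*}
Since $U^{-2}g-1+s(1-sL)=(1+2s)L-2$, it follows in the same way that
\[
\partial X=\frac{(1+2s)L-2}{w}\,\overline{\db f},\qquad\db X=-\frac{1-sL}{w}\,\overline{\partial f}.
\]
Therefore
\begin{equation}\label{key}
dY\wedge dX=(1-sL)\Big[L\,|\partial f|^2+\big((1+2s)L-2\big)|\db f|^2\Big]\,dz\wedge d\bar z .
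\end{equation}
By \eqref{logs}, both coefficients are positive.

\emph{Step 3: boundary terms.} We integrate \eqref{key} over a large disc from which we remove discs of radius $r\to0$ around the zeros and poles of $w$.

Near a zero, $L\asymp g\asymp\log(1/r)$, $f=O(1/L)$ and $\nabla f=O(1/(rL^2))$. So $X=O(1/(|w|L))$ and $dY=O(|w|/(rL))$, and $\oint X\,dY=O(L^{-2})\to0$.

Near a pole, $s^2g$ is a smooth positive function of $1/s$, so $f$ is $\bar w^2$ times a smooth function. Hence $Y=O(|w|)$, $\partial f=O(|w|^2)$ and $\db f=O(|w|^2/r)=O(|w|^3)$. Since $1-sL=O(|w|^{-2})$ and $(1+2s)L-2=O(|w|^{-4})$, we get $dX=O(1/|w|)$. So $\oint X\,dY=-\oint Y\,dX=O(r)$.

At infinity, \eqref{infty} and $a\neq0$ show that $\phi-\bar ag$ is a smooth function of $1/z$. Hence $f=\bar a+O(1/\log|z|)$ and $\nabla f=O(1/(|z|\log^2|z|))$. So $X=O(|z|/\log|z|)$ and $dY=O(1/(|z|^2\log|z|))$, and again $\oint X\,dY\to0$.

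Thus the integral of \eqref{key} vanishes, and $f\equiv\bar a$. Then \eqref{eqf} reads $(1/w)'=1/a$.
\end{proof}

Combining a Pohozaev-type identity with a sum of squares is in the spirit of Weinberger's argument \cite{We}. Unlike the calibrations of \cite{Du,DFMSS,Li}, identity \eqref{key} uses the equation, and so it constrains critical points that are not minimizers.

\section{Repulsion of the cores}\label{sec:rep}

In this section we fix an admissible sequence, and the indices $i,j,l$ run over its cores. We set $\lambda=\max_j\lambda_j$, $D_j=B(z_j,2R\lambda_j)$, $r_j(z)=|z-z_j|+\lambda_j$ and $\chi=\psi_0-k$.

\subsection{The far field}

Let $\Gamma(r)=\frac2\pi K_0(2r)$, where $K_0$ is the modified Bessel function. As a radial function it satisfies $(1-\partial\db)\Gamma=\delta_0$, and $\Gamma(r)=\frac2\pi\log\frac1r+O(1)$ near $0$. Let $\gamma=-\Gamma'$. Then $0<\Gamma\lesssim\gamma\asymp(r^{-1}+r^{-1/2})e^{-2r}$, and $r\gamma(r)$ is decreasing.

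Let $\zeta$ be a cut-off equal to $0$ on the discs $B(z_j,R\lambda_j)$ and to $1$ outside the discs $D_j$, with a fixed radial profile at scale $\lambda_j$ in $D_j$. We set
\[
u=\zeta w,\qquad S_j=\mathbf 1_{D_j}\,w\,\db\zeta,\qquad A_j=\int S_j=O(\lambda_j).
\]
We call $A_j$ the \emph{charge} of core $j$.

\begin{lem}\label{lem:far}
On the whole plane, $|u|+|\chi|\lesssim\sum_j\lambda_j\gamma(r_j)$ and
\begin{equation}\label{far}
\Big|\bar\chi+\sum_jA_j\Gamma(r_j)\Big|\lesssim\sum_j\lambda_j^2\,\gamma(r_j)\log\Big(2+\frac{\min(r_j,1)}{\lambda_j}\Big)\lesssim\lambda .
\end{equation}
\end{lem}

\begin{proof}
Define $S$ and $T$ by $\db u=\bar\chi+S$ and $\partial\bar\chi=u+T$. Since $u,\chi\in H^1$,
\begin{equation}\label{green}
u=-\partial\Gamma*S-\Gamma*T,\qquad\bar\chi=-\Gamma*S-\db\Gamma*T .
\end{equation}
By Lemma~\ref{lem:sys}, $|S-S_j|+|T|\lesssim1$ on $D_j$. Outside these discs, with absolute constants,
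\begin{equation}\label{src}
|S|\lesssim\varepsilon|u|^2,\qquad|T|\lesssim|u|^3+\varepsilon|u||\chi| .
\end{equation}
Let $b_j=\lambda_jr_j^{-1}e^{-3r_j/2}$. Then $\gamma*(\lambda_j^{-1}\mathbf 1_{D_j})\lesssim b_j$, and $\gamma*b_j\le C_0b_j$ with $C_0$ absolute. From \eqref{small}, \eqref{green} and \eqref{src},
\[
|u|+|\chi|\le C\sum_jb_j+C_1(t_0^2+\varepsilon)\,\gamma*|u|,
\]
with $C_1$ absolute. For $t_0$ small, iterating this inequality gives $|u|+|\chi|\lesssim\sum_jb_j$. Inserting this in \eqref{src} yields $|S-\sum_jS_j|+|T|\lesssim\sum_jb_j^2$ on $\C$. The lemma now follows from \eqref{green} and the elementary bounds
\begin{gather*}
\gamma*b_j^2\lesssim\lambda_j^2\gamma(r_j)\log\big(2+\min(r_j,1)/\lambda_j\big),\\
\gamma*|S_j|\lesssim\lambda_j\gamma(r_j),\qquad|\Gamma*S_j-A_j\Gamma(r_j)|\lesssim\lambda_j^2\gamma(r_j).\qedhere
\end{gather*}
\end{proof}

\subsection{Positivity of the charges}

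\begin{lem}\label{lem:charge}
For every core, $\lambda_j\asymp\lambda$ and $A_j/\lambda$ converges to a real number $a_j>0$. The pair $(w,\psi_0/\lambda_j)(z_j+\lambda_j\,\cdot)$ converges to a solution of \eqref{red}. Finally, with $G_{ij}=\Gamma(d_{ij}+\lambda_i)$,
\begin{equation}\label{cap}
\sum_iA_iG_{ij}=k+O(\lambda).
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: $\Psi=O(\lambda)$ on $D_j$.} By \eqref{far}, $\psi_0=c+O(\lambda)$ on $D_j$ for some number $c$. On $\partial D_j$ we have $|\Psi|\le2|\psi_0|$. Since $\db\Psi=O(1)$, the map $\Psi$ is within $O(\lambda_j)$ of a holomorphic map on $D_j$. So $|\Psi|\lesssim|c|+\lambda$ on $D_j$. If $\lambda=o(|c|)$, then $w=\psi_1/\psi_0$ is uniformly bounded on $D_j$, which is impossible because $\omega_j$ is onto. Hence $c=O(\lambda)$. Evaluating \eqref{far} at $z_j$ gives \eqref{cap}.

\emph{Step 2: large cores.} Call core $j$ \emph{large} if $\lambda_j\asymp\lambda$, and \emph{small} if $\lambda_j=o(\lambda)$. For a large core, Step 1 and \eqref{far} show that $\lambda_j^{-1}\Psi(z_j+\lambda_jy)$ converges locally uniformly to a map of size $O(\log(2+|y|))$. Passing to the limit in \eqref{eqpsi} gives a solution of \eqref{red}. By Proposition~\ref{prop:rigid}, $\omega_j$ is given by $a/(y-y_0)$ with $a\ne0$, and then $A_j/\lambda_j\to\pi a$. So $a_j:=\lim A_j/\lambda$ is non-zero.

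\emph{Step 3: sign.} The function $F=\sum_iA_i\Gamma(|\cdot-z_i|)$ solves $\partial\db F=F$ outside the discs $B(z_i,\lambda_i)$ and vanishes at infinity. By \eqref{cap}, $F=k+O(\lambda)$ on the boundaries of these discs. The maximum principle gives $|\Im F|\le C\lambda$ and $\Re F\le k+C\lambda$. On the other hand, for fixed $M>1$,
\[
F=k-\tfrac2\pi A_j\log M+O(\lambda)\quad\text{on }|z-z_j|=M\lambda_j,
\]
with a constant independent of $M$ once the index of the sequence is large. Letting $M\to\infty$, we obtain $\Im a_j=0$ and $\Re a_j\ge0$. Thus $a_j>0$ for large cores.

\emph{Step 4: there is no small core.} Suppose that $j$ is small, and let $i$ be a nearest large core. Put $d=d_{ij}$ and $\ell=\Gamma(\lambda)-\Gamma(d)$, so that $\ell\to\infty$. By \eqref{cap},
\begin{equation}\label{cap2}
\sum_l\Re A_l\,(G_{li}-G_{lj})=O(\lambda).
\end{equation}
We estimate each term using $|\Gamma(r)-\Gamma(r')|\lesssim|\log(r/r')|$. The term $l=i$ equals $(a_i+o(1))\lambda\ell$. If $l$ is another large core, then $d_{li}\le2d_{lj}$ and $\Re A_l>0$, so its term is at least $-C\lambda$. If $l$ is small, then either $d_{li}$ and $d_{lj}$ are within a factor $2$ of each other, or both are at most $2d$. In both cases $|G_{li}-G_{lj}|\lesssim\ell+\log(\lambda/\lambda_l)$, and the term is $o(\lambda\ell)$. This contradicts \eqref{cap2}.
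\end{proof}

\subsection{Balance of forces}

\begin{prop}\label{prop:one}
An admissible sequence has exactly one core. Let $\lambda_0=k/(2\log(1/k))$. After a translation, $w(\lambda_0z)\to1/z$ outside a finite set, and
\[
\lambda_0^{-1}\Psi(\lambda_0z)\to g(|z|^{-2})\,(1,z^{-1},z^{-2})\quad\text{locally uniformly}.
\]
\end{prop}

\begin{proof}
Suppose that there are at least two cores, and let $d=\min_{i\ne j}d_{ij}\gg\lambda$. We do not assume that $d$ is bounded above or below. By \eqref{stress}, the smooth form
\[
\Omega=d\psi_1-\psi_0\partial w\,dz-(W+k\bar\psi_0-k^2)\,d\bar z
\]
is closed on $\C$. By \eqref{eqpsi}, where $|w|\le t_0$ it reads
\begin{equation}\label{Om}
\Omega=w\,\partial\chi\,dz+\big(|\chi|^2+O(|w|^4)\big)\,d\bar z .
\end{equation}
We integrate it over the boundary of the Voronoi cell $\mathcal V_j=\{z:|z-z_j|\le|z-z_i|\text{ for all }i\}$.

Let $z\in\partial\mathcal V_j$, $r=|z-z_j|\ge d/2$ and $\rho=\min(r,1)/2$. On $B(z,\rho)$, Lemma~\ref{lem:far} gives $|w|+|\chi|\lesssim\lambda\gamma(r)=o(1)$ and
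\[
\bar\chi+\sum_iA_i\Gamma(|\cdot-z_i|)=O\big(\lambda^2\gamma(r)\log(\rho/\lambda)\big)=o\big(\lambda\rho\gamma(r)\big).
\]
Rescale this disc to the unit disc. The functions $w/(\lambda\gamma(r))$ and $(\chi-\chi(z))/(\lambda\rho\gamma(r))$ are then bounded. By interior estimates for \eqref{eqw}--\eqref{eqpsi}, they are bounded in $C^2(B_{1/2})$. By interpolation, the last display may therefore be differentiated once. Set $\chi_0=-\lambda\sum_ia_i\Gamma(|\cdot-z_i|)$, which is real. Since $\partial\bar\chi=(1+o(1))w$, we obtain, uniformly on $\partial\mathcal V_j$,
\[
|\chi-\chi_0|+|\partial\chi-\partial\chi_0|+|w-\partial\chi_0|=o(\lambda\gamma(r)).
\]
The set $\partial\mathcal V_j$ lies in a bounded number of lines at distance at least $d/2$ from $z_j$. Moreover
\[
\int_\R\gamma\big(\sqrt{d^2/4+t^2}\big)^2dt\lesssim\gamma(d),
\]
both sides being of order $1/d$ for $d\le1$ and of order $e^{-2d}/\sqrt d$ for $d\ge1$. Stokes' formula applies on $\mathcal V_j$ because $\Omega$ decays exponentially. With \eqref{Om}, it gives
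\[
\int_{\partial\mathcal V_j}(\partial\chi_0)^2dz+\chi_0^2\,d\bar z=o(\lambda^2\gamma(d)).
\]
The form on the left is closed in $\mathcal V_j\setminus\{z_j\}$. As $z\to z_j$, the difference $\partial\chi_0-\lambda a_j/(\pi(z-z_j))$ tends to $\frac\lambda2\sum_{i\ne j}a_i\gamma(d_{ij})(\bar z_j-\bar z_i)/d_{ij}$. Shrinking the contour to $z_j$, we get
\begin{equation}\label{force}
\sum_{i\ne j}a_ia_j\,\gamma(d_{ij})\,\frac{\bar z_j-\bar z_i}{d_{ij}}=o(\gamma(d))\qquad\text{for every }j .
\end{equation}
Let $z_1$ belong to a closest pair, and let $I=\{i:d_{i1}=O(d)\}$. If $j\in I$ and $i\notin I$, then $\gamma(d_{ij})=o(\gamma(d))$. Multiplying \eqref{force} by $z_j-z_1$ and summing over $j\in I$ yields
\[
\sum_{i,j\in I,\ i<j}a_ia_j\,d_{ij}\gamma(d_{ij})=o(d\gamma(d)).
\]
This is absurd, since all $a_i$ are positive.

So there is one core. Now \eqref{cap} reads $A_1\Gamma(\lambda)=k+O(\lambda)$, whence $A_1/(\pi\lambda_0)\to1$. The stated limits follow from Lemma~\ref{lem:charge} and Proposition~\ref{prop:rigid}.
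\end{proof}

\section{Control of the perturbation \texorpdfstring{$m-m_*$}{m-m*}}\label{sec:pert}

It remains to exclude bubbles inside the core and to prove uniqueness. Such bubbles could be far smaller than any error term above, so we must compare $m$ with the exact skyrmion.

\begin{prop}\label{prop:uniq}
There is no admissible sequence in which no term is a translate of $m_*$.
\end{prop}

Throughout this section we suppose that such a sequence exists. Proposition~\ref{prop:one} applies to $m$ and to $m_*$. We let $\varepsilon$ denote the larger of the two corresponding quantities from Lemma~\ref{lem:bub}. Since $Q(m_*)=-1$, the core of $m_*$ is its only bubble. So $m_*(\lambda_0\,\cdot)$ converges uniformly, and by Lemma~\ref{lem:sys} the limits in Proposition~\ref{prop:one} hold for $m_*$ in $C^\infty_\loc$.

We now redefine $\lambda=1/\partial v_*(0)=(1+o(1))\lambda_0$, and replace $m$ and $\Psi$ by $m(\lambda\,\cdot)$ and $\lambda^{-1}\Psi(\lambda\,\cdot)$, and likewise for $m_*$. Then $\lambda|\Psi|\le\varepsilon$, $\Psi$ is locally bounded, and
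\begin{equation}\label{resc}
\begin{aligned}
\db w&=\lambda^2U^{-2}\bar\psi_0-\lambda k,&\db\psi_0&=\bar\mu(UW'-2\lambda^2|\Psi|^2),\\
\db v&=\lambda kv^2-\lambda^2V^{-2}\bar\psi_2,&\db\psi_1&=|\mu|^2W'+\lambda^2m_3|\Psi|^2-\lambda k\psi_0,\\
\db(\psi_2\partial v)&=-\partial(W+\lambda k\bar\psi_0),\quad&\db\psi_2&=\mu(VW'+2\lambda^2|\Psi|^2)-2\lambda k\psi_1 .
\end{aligned}
\end{equation}
By axial symmetry and the last equation, we have on $B_2$
\begin{equation}\label{taylor}
v_*=z+O(|z|^3),\qquad\psi_{2*}=\tfrac12\bar z^2+O(|z|^4),\qquad|\Psi_*|\asymp|z|^2,
\end{equation}
and the two expansions may be differentiated. A hat denotes the difference with the skyrmion: $\hat m=m-m_*$, $\hat\Psi=\Psi-\Psi_*$, and so on. We write $\xi=v-v_*$.

\subsection{Concentration at the origin}

The vector $\Psi$ lies in the complex line spanned by $(1,w,w^2)$, and these lines embed $\Sp$ in $\C P^2$. Let $\Pi(m)$ be the orthogonal projection onto the complement of this line. From $\Pi(m)\Psi=\Pi(m_*)\Psi_*=0$ we obtain
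\begin{equation}\label{line}
|\Psi_*||\hat m|\lesssim|\Pi(m)\Psi_*|\le|\hat\Psi|,\qquad|\Pi(m_*)\hat\Psi|\lesssim|\Psi||\hat m| .
\end{equation}
In particular, $\hat m\to0$ locally uniformly in $\C\setminus\{0\}$. By Brouwer's theorem, we can thus translate $m$ by $o(1)$ so that
\begin{equation}\label{mod}
\int_{1<|z|<2}\xi=0 .
\end{equation}
We measure the perturbation by the positive quantity
\[
\Lambda=\big(\|\hat m\|_{L^2(\C)}^2+\lambda^2\|\hat\Psi\|_{L^2(\C)}^2\big)^{1/2}.
\]

\begin{lem}\label{lem:conc}
We have $\|\nabla\hat\Psi\|_{L^2(\C)}\lesssim\Lambda$ and, for every fixed $M>0$,
\begin{equation}\label{conc}
\|\hat\Psi\|_{L^2(B_M)}=o(\Lambda),\qquad\int_{B_M}|\hat m|^2=(1+o(1))\Lambda^2 .
\end{equation}
In particular, $\Lambda\to0$.
\end{lem}

\begin{proof}
By \eqref{resc}, $|\db\hat\Psi|\lesssim|\hat m|+\varepsilon\lambda|\hat\Psi|$. Since $\hat\Psi\in H^1(\C)$, this gives the gradient bound. As $m_*$ has a non-constant limit, every constant vector $c\in\C^3$ satisfies $|c|\lesssim\|\Pi(m_*)c\|_{L^2(B_1)}$. So \eqref{line} and Poincar\'e's inequality show that $\hat\Psi/\Lambda$ is bounded in $H^1_\loc$.

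On compact subsets of $\C\setminus\{0\}$ we have $|\xi|\asymp|\hat m|$ and
\begin{equation}\label{dbxi}
|\db\xi|=o(1)\big(|\xi|+|\hat\Psi|\big).
\end{equation}
Hence $\xi/\Lambda$ converges in $L^2_\loc(\C\setminus\{0\})$ to a holomorphic function $\xi_\infty$. By Fatou's lemma, $\int|\xi_\infty|^2(1+|z|^2)^{-2}<\infty$. Its Laurent series therefore reduces to a constant, which is $0$ by \eqref{mod}. Being bounded in $L^2$, $\hat m/\Lambda$ then tends to $0$ in $L^1_\loc(\C)$. Consequently any limit of $\hat\Psi/\Lambda$ is entire with finite Dirichlet integral, hence constant, hence $0$ by \eqref{line}. This is the first part of \eqref{conc}.

Outside a fixed disc, $|w|$ and $|w_*|$ are at most $t_0$, and \eqref{resc} gives, with absolute constants,
\[
\lambda^{-1}\big|\db\hat w-\lambda^2\overline{\hat\psi_0}\big|+\big|\db\hat\psi_0-\overline{\hat w}\big|\lesssim(t_0+\varepsilon)\big(|\hat w|+\lambda|\hat\psi_0|\big).
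\]
So in that region
\[
\Re\db(\hat w\hat\psi_0)\ge\tfrac12\big(|\hat w|^2+\lambda^2|\hat\psi_0|^2\big)\gtrsim|\hat m|^2+\lambda^2|\hat\Psi|^2 .
\]
Integrating against a cut-off equal to $1$ near infinity, we see that the exterior of a fixed disc contributes $o(\Lambda^2)$ to $\Lambda^2$. So does every fixed annulus, and \eqref{conc} follows.
\end{proof}

\begin{lem}\label{lem:quart}
We have $\int|\hat m|^4=o(\Lambda^2)$.
\end{lem}

\begin{proof}
By \eqref{tree}, $\hat m$ is uniformly close to the sum of the terms in \eqref{tree} that correspond to bubbles inside the core. If there is none, then $\|\hat m\|_{L^\infty}\to0$ and we are done. Otherwise let $\omega$ be such a bubble with the largest scale $\rho$, and let $z'\to0$ be its center. Then $\omega(\infty)=-e_3$. For every fixed $t>0$, the set $\{|\hat m|\ge t\}$ has measure at most $C_t\rho^2$, so that $\int|\hat m|^4\le t^2\Lambda^2+16C_t\rho^2$. It suffices to prove that $\rho=o(\Lambda)$.

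Suppose that $\Lambda\lesssim\rho$. By Fatou's lemma, $\omega+e_3\in L^2$. Let $\Psi^\sharp=\rho^{-1}\Psi(z'+\rho\,\cdot)$. By Lemma~\ref{lem:conc} and \eqref{taylor}, $\limsup\|\nabla\Psi^\sharp\|_{L^2(B_M)}$ is bounded independently of $M$. The mean of $\Psi^\sharp$ on $B_1$ is bounded too: otherwise we would obtain in the limit a constant $c\ne0$ with $\Pi(\omega)c\equiv0$. So $\Psi^\sharp$ converges to a map with finite Dirichlet integral, which is continuous because $\db\Psi^\sharp$ is bounded.

By \eqref{resc}, the last component $\phi$ of this map satisfies $\db\phi=\bar v_\omega(1+|v_\omega|^2)^{-2}$, where $v_\omega$ is the rational function representing $\omega$ in the chart $v$. The first component is $v_\omega^2\phi$. Thus $(v_\omega,\phi)$ solves \eqref{red}. Proposition~\ref{prop:rigid} gives $v_\omega=a/(z-z_0)$ with $a\ne0$, which contradicts $\omega+e_3\in L^2$.
\end{proof}

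\subsection{A virial identity near the origin}

\begin{proof}[Proof of Proposition~\ref{prop:uniq}]
We write $\simeq$ for equality up to $o(\Lambda^2)$.

\emph{Step 1: choice of a radius.} The function $\db\hat\Psi$ is bounded, and is $O(\Lambda)$ in $L^2$. So it is $O(\Lambda^{9/10})$ in $L^{20/9}$, and $\|\hat\Psi\|_{L^\infty(B_2)}\lesssim\Lambda^{9/10}$. The interval $[\Lambda^{2/5},\Lambda^{3/8}]$ contains an unbounded number of dyadic radii. We can therefore choose $r$ in it such that, on $\mathcal A=B_{2r}\setminus B_r$,
\begin{equation}\label{ann}
\|\hat m\|_{L^2(\mathcal A)}+\|\nabla\hat\Psi\|_{L^2(\mathcal A)}=o(\Lambda).
\end{equation}
Note that $r^3=o(\Lambda)$ and $\Lambda^{9/10}=o(r^2)$. By \eqref{line} and \eqref{taylor}, $\hat m\to0$ uniformly on $B_2\setminus B_r$, so that $|\xi|\asymp|\hat m|$ and \eqref{dbxi} hold there. On $B_{2r}$ we have $|\Psi|\lesssim r^2$ and $U\lesssim r^2+|\hat m|^2$. By Lemma~\ref{lem:quart},
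\begin{equation}\label{negl}
\int_{B_{2r}}(U^2+r^4)\simeq0 .
\end{equation}

\emph{Step 2: three identities.} Write $\psi=\psi_2$. Recall that $|\psi_0|=U|\Psi|$, $|\psi_1|=|\mu||\Psi|$ and $U=|\mu|^2+U^2$. Up to errors $O(U^2+r^4)$, system \eqref{resc} gives on $B_{2r}$
\[
\db\psi_1=|\mu|^2,\qquad z\,\db\psi=z\mu,\qquad-(W+\lambda k\bar\psi_0)=|\mu|^2+\text{const}.
\]
Let $\vartheta$ be a standard radial cut-off, equal to $1$ on $B_r$ and supported in $B_{2r}$. By \eqref{negl},
\[
\int\vartheta|\mu|^2\simeq-\int\db\vartheta\,v\psi,\qquad\int\vartheta z\mu\simeq-\int\db\vartheta\,z\psi,\qquad\int\partial(z\vartheta)|\mu|^2\simeq\int\db\vartheta\,z\psi\,\partial v .
\]
We add these with coefficients $3,-4,-1$ and take the real part. Since $z\partial\vartheta$ is real and $\int(2\vartheta+z\partial\vartheta)|z|^2=0$, we obtain
\begin{equation}\label{vir}
2\int\vartheta|\bar\mu-z|^2\simeq\int z\partial\vartheta\,\big(|\mu|^2-|z|^2\big)-\Re\int\db\vartheta\,\psi\,\big[3(v-z)+z(\partial v-1)\big].
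\end{equation}

\emph{Step 3: the right-hand side.} On $\mathcal A$, by \eqref{taylor},
\begin{gather*}
v-z=\xi+O(r^3),\qquad\partial v-1=\partial\xi+O(r^2),\qquad\psi=\tfrac12\bar z^2+\hat\psi+O(r^4),\\
|\mu|^2-|z|^2=2\Re(\bar z\xi)+|\xi|^2+O(U^2+r^4).
\end{gather*}
We insert these in \eqref{vir}, and integrate by parts wherever $\partial\xi$ multiplies $\psi_{2*}$. By \eqref{ann}, \eqref{negl} and $r^3=o(\Lambda)$, the remainders and the term $|\xi|^2$ contribute $o(\Lambda^2)$. This leaves
\begin{equation}\label{vir2}
2\int\vartheta|\bar\mu-z|^2\simeq\Re\Big[\int_{\mathcal A}b(|z|)\,\bar z\xi-\int\db\vartheta\,\hat\psi\,\partial(z\xi)-2\int\db\vartheta\,\hat\psi\,\xi\Big],
\end{equation}
for a uniformly bounded function $b$. We treat the three terms in turn. By \eqref{dbxi}, $\|\db\xi\|_{L^2(B_2\setminus B_r)}=o(\Lambda)$.

The integral $\oint_{|z|=t}z^{-2}\xi\,dz$ is $O(\Lambda)$ for some $t\in[1,2]$. By Stokes' formula and the Cauchy-Schwarz inequality, it is $O(\Lambda/r)$ for all $t\in[r,2r]$. Hence
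\[
\int_{\mathcal A}b\,\bar z\xi=\frac1i\int_r^{2r}b(t)\,t^3\oint_{|z|=t}\frac{\xi}{z^2}\,dz\,dt=O(r^3\Lambda)\simeq0 .
\]

For the second term, let $c=O(\Lambda^{9/10})$ be the mean of $\hat\psi$ on $\mathcal A$. Then
\[
\int\db\vartheta\,\hat\psi\,\partial(z\xi)=c\int z\partial\vartheta\,\db\xi-\int z\xi\,\partial\big((\hat\psi-c)\db\vartheta\big).
\]
The first integral on the right contributes $O(\Lambda^{9/10}r\Lambda)$. The second is $O(\|\xi\|_{L^2(\mathcal A)}\|\nabla\hat\psi\|_{L^2(\mathcal A)})$ by Poincar\'e's inequality. Both are $o(\Lambda^2)$.

For the third term, let $\vartheta_1\ge0$ be a fixed cut-off, equal to $1$ on $B_1$ and supported in $B_2$. On $B_2\setminus B_r$, by \eqref{resc},
\[
\db\hat\psi=\bar\xi+O(|z||\xi|)+o(1)\big(|\xi|+|\hat\Psi|\big).
\]
By \eqref{conc}, $\int_{B_2}|z||\hat m|^2\simeq0$ and $\int\db\vartheta_1\,\hat\psi\xi\simeq0$. Therefore
\[
\int\db\vartheta\,\hat\psi\,\xi\simeq\int(\vartheta_1-\vartheta)\,\db(\hat\psi\xi)\simeq\int(\vartheta_1-\vartheta)|\xi|^2 .
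\]

\emph{Step 4: conclusion.} Identity \eqref{vir2} has become
\[
\int\vartheta|\bar\mu-z|^2+\int(\vartheta_1-\vartheta)|\xi|^2\simeq0 .
\]
On $B_{2r}$ we have $|\hat m|^2\lesssim|\bar\mu-z|^2+U^2+r^4$. With \eqref{negl}, this gives $\int_{B_1}|\hat m|^2=o(\Lambda^2)$, which contradicts \eqref{conc}.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{Proof of Theorem~\ref{thm:liou}}

If the theorem failed for some $N$ and $\delta$, there would be an admissible sequence in which no term is a translate of $m_*$. This contradicts Proposition~\ref{prop:uniq}. \qed

\subsection{Decomposition of almost static fields}

We return to the variable $x$, and fix $h>1$. Constants may now depend on $h$. Let $\mathcal H(m)=-m\times(m\times\heff(m))$. Then
\begin{equation}\label{Htau}
|\mathcal H(m)-\tau(m)|\lesssim|\nabla m|+|m-e_3| .
\end{equation}

\begin{lem}\label{lem:PS}
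Let $m_n\in H^2_*$ have bounded energy, with $\mathcal H(m_n)\to0$ in $L^2$. Along a subsequence, there are finitely many critical points $\mathfrak m_j\not\equiv e_3$, points $x_j^n$ with diverging mutual distances, and bubbles $\omega_l$, such that
\begin{gather*}
m_n-e_3-\sum_j\big(\mathfrak m_j(\cdot-x^n_j)-e_3\big)\to0\quad\text{in }L^2,\\
E(m_n)\to\sum_jE(\mathfrak m_j)+4\pi\sum_l|Q(\omega_l)|,\qquad Q(m_n)\to\sum_jQ(\mathfrak m_j)+\sum_lQ(\omega_l).
\end{gather*}
\end{lem}

\begin{proof}
Fix $\epsilon>0$ small. By \eqref{coer}, the points $x$ with $\|m_n-e_3\|_{H^1(B(x,1))}\ge\epsilon$ stay within a bounded distance $R_0$ of finitely many sequences $x_j^n$ with diverging mutual distances. Elsewhere $|m_n-e_3|\lesssim\epsilon$, by \eqref{Htau} and Theorem~\ref{thm:QT}(a). In that region, denoting the first two components by a prime,
\[
\mathcal H(m)'=\Delta m'-hm_3m'+O\big(|m'|(|\nabla m|+|\nabla m|^2)\big),\qquad|\nabla m_3|\lesssim|m'||\nabla m'| .
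\]
For $M>R_0$, we test this against $\zeta^2m_n'$, where $\zeta$ vanishes on the discs $B(x_j^n,M)$, equals $1$ outside the discs $B(x_j^n,2M)$, and $|\nabla\zeta|\lesssim1/M$. For $\epsilon$ small we obtain
\[
\int\zeta^2\big(|\nabla m_n|^2+|m_n-e_3|^2\big)\lesssim M^{-2}+\|\mathcal H(m_n)\|_{L^2}^2 .
\]
So no mass, energy or degree is lost away from the points $x^n_j$. We apply Theorem~\ref{thm:QT}(b) to each $m_n(\cdot+x_j^n)$. The weak limits are critical points, and we discard those equal to $e_3$. The terms $E_{DMI}$ and $E_Z$ pass to the limit by strong $L^2_\loc$ convergence.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We choose $h_*\ge h_1(N+1,\delta/2)$ so large that $4\pi(N+2)h_*^{-1/2}\le\delta/2$. Let $E_\infty$ and $Q_\infty$ be the limits of the energy and the degree of $m(t)$. Let $\mathcal D=\alpha\int_0^\infty\|\mathcal H(m)\|_{L^2}^2\,dt$, which is finite by \eqref{diss} and \eqref{coer}.

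\emph{Step 1: identification of the profiles.} Let $t_n\to\infty$. There are $s_n\in[t_n,t_n+1]$ with $\mathcal H(m(s_n))\to0$ in $L^2$, and $m(t_n)-m(s_n)\to0$ in $L^2$ by \eqref{diss}. We apply Lemma~\ref{lem:PS} to $m(s_n)$ and set
\[
\Sigma=\sum_j|Q(\mathfrak m_j)|+\sum_l|Q(\omega_l)|+\sum_{i=1}^p\max(1,|q_i|).
\]
By Theorem~\ref{thm:struwe},
\begin{gather}
Q(m_0)=\sum_jQ(\mathfrak m_j)+\sum_lQ(\omega_l)-\sum_iq_i,\label{count}\\
\sum_j\big(E(\mathfrak m_j)-4\pi|Q(\mathfrak m_j)|\big)+4\pi\Sigma+\mathcal D\le E(m_0).\label{budget}
\end{gather}
The first identity gives $\Sigma\ge N$. By \eqref{coer}, each term of the sum in \eqref{budget} is at least $-4\pi h^{-1/2}|Q(\mathfrak m_j)|$. With \eqref{thr}, this yields first $\Sigma\le N+1$, and then
\[
E(\mathfrak m_j)-4\pi|Q(\mathfrak m_j)|\le8\pi-\delta/2\qquad\text{for each }j .
\]
By Theorem~\ref{thm:liou}, each $\mathfrak m_j$ is a translate of $m_*$.

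The absolute values of the terms on the right of \eqref{count} add up to an integer in $[N,N+1]$ with the parity of $N$. This integer is $N$, so all non-zero terms have the sign of $Q(m_0)$, and there is none if $N=0$. Let $J$ be the number of profiles and $K=\sum_l|Q(\omega_l)|$. Then
\begin{equation}\label{JK}
E_\infty=JE_*+4\pi K,\qquad|Q_\infty|=J+K\le N,
\end{equation}
and $J=0$ if $Q(m_0)\ge0$.

\emph{Step 2: convergence for all times.} Since $E_*\ne4\pi$, the relations \eqref{JK} determine $J$ and $K$, which therefore do not depend on the sequence $(t_n)$. Hence the infimum over $x_1,\dots,x_J$ of
\[
\Big\|m(t)-e_3-\sum_j\big(m_*(\cdot-x_j)-e_3\big)\Big\|_{L^2}+\sum_{i<j}|x_i-x_j|^{-1}
\]
tends to $0$ as $t\to\infty$. Choosing almost minimizers $x_j(t)$, we obtain \eqref{res} with $\eta\to0$ in $L^2$. The energy is a quadratic form in $m-e_3$, $\eta$ is bounded in $H^1$, and $m_*\in H^2_*$. So $E(m(t))=JE_*+\frac12\|\nabla\eta(t)\|_{L^2}^2+o(1)$, and $\frac12\|\nabla\eta\|_{L^2}^2\to4\pi K$.

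\emph{Step 3: proof of (i).} We may assume $N\ge1$. Let $\pm$ be the sign of $Q(m_0)$. By Step 2, $E_{ex}(m(t))\to JE_{ex}(m_*)+4\pi K$. So \eqref{bogo} and \eqref{JK} give $\|\mathcal B_\pm(m(t))\|_{L^2}^2\to J\|\mathcal B_\pm(m_*)\|_{L^2}^2$. Together with weak convergence around each $x_j(t)$, this implies
\[
\mathcal B_\pm(m(t))-\sum_j\mathcal B_\pm(m_*)(\cdot-x_j(t))\to0\quad\text{in }L^2 .
\]
We take the divergence, using $\operatorname{div}\mathcal B_\pm(m)=\Delta m\pm2\partial_1m\times\partial_2m$, and expand with \eqref{res}. The mixed terms have the form $\partial_2(\partial_1u\times u')+\partial_1(u'\times\partial_2u)$, where $u$ is one of the maps $m_*(\cdot-x_j)-e_3$, and $u'$ is another one or $\eta$. They are divergences of fields that tend to $0$ in $L^2$. Thus
\[
\Delta\eta\pm2\partial_1\eta\times\partial_2\eta\to0\quad\text{in }\dot H^{-1}(\R^2).
\]
By Wente's inequality, this persists if we replace $\eta(t_n)$ by a compactly supported map at $H^1$-distance $o(1)$. It is also invariant under dilations. So we may shrink the support into $B_1$ and apply Theorem~\ref{thm:BC}, which gives the decomposition in (i). In the original variables the scales tend to $0$, because $\eta\to0$ in $L^2$. The energies of the bubbles add up to $4\pi K$.

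\emph{Step 4: proof of (ii) and (iii).} Inequality \eqref{budget} now reads
\begin{equation}\label{budget2}
JE_*+4\pi(\Sigma-J)+\mathcal D\le E(m_0),
\end{equation}
and $\Sigma\ge N$ gives (ii). Assume the hypothesis of (iii). If $\mathcal D=0$, then $m_0$ is a critical point, hence a translate of $m_*$, and the solution is constant. If $\mathcal D>0$, then \eqref{budget2} forces $J>N-1$. So $J=N$, $K=0$ and $\eta\to0$ in $H^1$. A singular time would give $\Sigma\ge N+1$ and $E(m_0)\ge NE_*+4\pi$, which is excluded because $E_*>0$. \qed

\appendix

\section{Results on bubbling}

We quote two classical theorems. Parameters $(z_l^n,\lambda_l^n)$ are called \emph{orthogonal} if, for $l\ne j$,
\begin{equation}\label{orth}
\frac{\lambda^n_l}{\lambda^n_j}+\frac{\lambda^n_j}{\lambda^n_l}+\frac{|z^n_l-z^n_j|}{\lambda^n_l+\lambda^n_j}\to\infty .
\end{equation}

\begin{thm}[\cite{DT,QT,LW}]\label{thm:QT}
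{\rm(a)} There is $\epsilon_0>0$ such that any $m\in H^2(B_1,\Sp)$ with $\|\nabla m\|_{L^2(B_1)}\le\epsilon_0$ and mean $\langle m\rangle$ satisfies
\[
\|m-\langle m\rangle\|_{H^2(B_{1/2})}\lesssim\|\nabla m\|_{L^2(B_1)}+\|\tau(m)\|_{L^2(B_1)} .
\]

{\rm(b)} Let $m_n\in H^2_\loc(\R^2,\Sp)$, with $\nabla m_n$ and $\tau(m_n)$ bounded in $L^2$. Along a subsequence, $m_n\rightharpoonup m_\infty$ in $H^1_\loc$, and there are finitely many bubbles $\omega_l$ and orthogonal parameters, with $z_l^n$ bounded and $\lambda_l^n\to0$, such that
\[
m_n-m_\infty-\sum_l\Big(\omega_l\Big(\frac{\cdot-z^n_l}{\lambda^n_l}\Big)-\omega_l(\infty)\Big)\to0\quad\text{in }L^\infty_\loc\cap H^1_\loc ,
\]
and $m_n(z_l^n+\lambda_l^n\,\cdot)\to\omega_l$ locally uniformly outside a finite set. In particular, on large discs the exchange energy and the integral defining $Q$ split between $m_\infty$ and the bubbles.
\end{thm}

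\begin{thm}[\cite{BrC}]\label{thm:BC}
Let $u_n$ be bounded in $H^1_0(B_1,\R^3)$, with $\Delta u_n\pm2\partial_1u_n\times\partial_2u_n\to0$ in $H^{-1}(B_1)$. Along a subsequence, there are finitely many bubbles $\omega_l$ and orthogonal parameters such that, extending $u_n$ by zero, $\nabla\big[u_n-\sum_l\omega_l((\cdot-z_l^n)/\lambda_l^n)\big]\to0$ in $L^2(\R^2)$.
\end{thm}

\section{Proof of Theorem~\ref{thm:struwe}}\label{app:struwe}

We follow \cite{St}. For data in $H^2_*$, \cite[Theorems 1.2 and 1.3]{BC} provide a solution in $C(H^2_*)\cap L^2_\loc(H^3_*)$, which satisfies \eqref{diss} and persists as long as its $H^2$ norm is bounded. Below, constants depend on $h$, $\alpha$ and the initial energy. By \eqref{coer}, \eqref{diss} and \eqref{Htau}, $m-e_3$ is bounded in $H^1$, and $\|\tau(m)\|_{L^2}^2$ is integrable on bounded time intervals.

\emph{A priori estimates.} We have $\partial_tm=\alpha\mathcal H+m\times\mathcal H$. By \eqref{Htau} and Young's inequality, any cut-off $0\le\zeta\le1$ satisfies
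\begin{equation}\label{locen}
\frac d{dt}\int\zeta^2\frac{|\nabla m|^2}2=-\int\zeta^2\tau\cdot\partial_tm-2\int\zeta\,(\nabla\zeta\cdot\nabla m)\cdot\partial_tm\le C\big(1+\|\nabla\zeta\|_{L^\infty}^2\big).
\end{equation}
Suppose that on some time interval $\sup_x\int_{B(x,\rho)}|\nabla m|^2\le\epsilon_1$, for a small absolute constant $\epsilon_1$. The localized Ladyzhenskaya inequality \cite[Lemma 3.1]{St} then gives
\[
\|\nabla m\|_{L^4}^4+\|\Delta m\|_{L^2}^2\lesssim\|\tau\|_{L^2}^2+\rho^{-2}.
\]
Next we pair the gradient of \eqref{llg} with $\nabla\Delta m$. The term $m\times\nabla\Delta m$ drops out. Using $|\nabla m|^2\le|\Delta m|$ and $\|\nabla^2m\|_{L^4}^2\lesssim\|\Delta m\|_{L^2}\|\nabla\Delta m\|_{L^2}$, we get
\[
\frac d{dt}\|\Delta m\|_{L^2}^2+\alpha\|\nabla\Delta m\|_{L^2}^2\le C\big(1+\|\nabla m\|_{L^4}^4\big)\big(1+\|\Delta m\|_{L^2}^2\big).
\]
By Gronwall's lemma, $m$ is bounded in $L^\infty H^2_*\cap L^2H^3_*$ on such a bounded interval, away from its left endpoint.

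\emph{Local existence.} We approximate $m_0\in H^1_*$ in $H^1$ by maps of $H^2_*$. By \eqref{locen}, the smallness condition holds for the corresponding solutions with a common $\rho$ on a common time interval. The above bounds allow us to pass to the limit. The limit is weakly continuous at $t=0$ and satisfies $E(m(t))\le E(m_0)$, so it is continuous in $H^1$ at $t=0$.

\emph{Singular times.} Let $T<\infty$ be such that the $H^2$ norm is unbounded as $t\uparrow T$. By \eqref{diss}, $m(t)$ converges to some $m(T)\in H^1_*$, strongly in $L^2$ and weakly in $H^1$. So $E_{DMI}$ and $E_Z$ converge. By \eqref{bogo} and lower semicontinuity, $E$ drops by at least $4\pi|q|$, where $q$ is the jump of $Q$.

Moreover, by the a priori estimates, there are $s_n\uparrow T$, $\rho_n\to0$ and $x_n$ such that $\int_{B(x_n,\rho_n)}|\nabla m(s_n)|^2>\epsilon_1$. By \eqref{locen}, $\int_{B(x_n,2\rho_n)}|\nabla m(t)|^2\ge\epsilon_1/2$ for $t\in[s_n-c\rho_n^2,s_n]$, with $c>0$ fixed. This interval contains a time $t_n$ with $\rho_n\|\tau(m(t_n))\|_{L^2}\to0$. Apply Theorem~\ref{thm:QT}(b) to $m(t_n,x_n+\rho_n\,\cdot)$. The weak limit is harmonic, and either it is non-constant or a bubble appears. In both cases an exchange energy of at least $4\pi$ concentrates on shrinking discs, so $E$ drops by at least $4\pi$.

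We restart the flow from $m(T)$. Since $E\ge0$, this happens only finitely many times. \qed

\end{document}
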